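\documentclass[a4paper]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\title{On sup-norm bounds for ramified Maa\ss\ newforms:\\ uniformity in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\op}{\mathfrak{o}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sR}{\mathsf{R}}
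\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lc}{\preccurlyeq}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\maketitle

\begin{abstract}
We bound the sup-norm of Hecke--Maa\ss\ newforms on $GL(2)$ over a number field $F$, with an implied constant that depends on $F$ only through its degree. The discriminant enters with exponent $3/8$ and the level with exponent $1/4$, which together make up the fourth root of the volume. Level and central character are arbitrary. The spectral parameters enter with exponent $3/8$ at complex places and $5/12$ at real places, and the latter exponent drops to $3/8$ once the discriminant is large.
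\end{abstract}

\tableofcontents

\section{Introduction}

A newform of level $\n$ on $GL_2$ over a number field $F$ lives on a space of volume about $\abs{d_F}^{3/2}\No(\n)$. The local bound for its sup-norm is the square root of this volume, times a factor depending on the eigenvalues. Iwaniec and Sarnak \cite{IS} were the first to save a power over the local bound. Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} did so over number fields for square-free level, Saha \cite{Sa} did so over $\Q$ for any level and character, and Assing \cite{As} united these two results.

In all of these works the field is fixed. Their amplifiers need many principal prime ideals of small norm, which a varying field need not have, and their lattice point counts lose powers of $d_F$. Here we let the field vary and save half of the local exponent in the discriminant. Families over varying fields have been studied in other spectral problems, see \cite{FHMM}, but we know of no earlier power saving for sup-norms in this aspect.

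Near the cusps we use the Whittaker expansion, as in \cite{As}. In the bulk we replace the amplifier by a theta lift.

\subsection{Set-up and basic definitions}

Let $F$ be a number field with ad\`ele ring $\A$, different $\df$, and $D=\abs{d_F}$. We write $v$ for a general place, $\nu$ for an archimedean one and $\p$ for a finite one. Absolute values are normalized, so $\abs{\cdot}_\nu$ is the square of the usual one if $\nu$ is complex. At $\p$ we have the ring $\op$, a uniformizer $\varpi$, a generator $\delta$ of $\df_\p$, and $q=\No(\p)$. We drop the index $\p$ when the place is clear.

Let $\psi$ be the standard character of $F\backslash\A$. Additive measures are self-dual, and $[SL_2]=SL_2(F)\backslash SL_2(\A)$ carries the Tamagawa measure. We normalize $d^\times y$ by $\vol(\op^\times)=1$ and by $d^\times y=dy/\abs{y}_\nu$ at infinity. Let $\cV$ be the volume of the group of id\`ele classes of norm one. Put $G=GL_2$, $n(x)=\mat1x01$ and $a(y)=\mat y001$. Let $K=\prod K_v$ be the usual maximal compact subgroup.

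Let $\pi$ be a unitary cuspidal automorphic representation of $G(\A)$ with conductor $\n=\prod\p^{n_\p}$, and put $N=\No(\n)$. Its central character $\omega$ has conductor $\mathfrak m=\prod\p^{m_\p}$. As in \cite{As}, each $\pi_\nu$ is spherical with real spectral parameter $t_\nu$. We set $T_\nu=\max(1,\abs{t_\nu})$ and
\[
\abs{T}_\R=\prod_{\nu\text{ real}}T_\nu,\qquad \abs{T}_\C=\prod_{\nu\text{ complex}}T_\nu^2,\qquad \abs{T}_\infty=\abs{T}_\R\abs{T}_\C,\qquad \cC=2DN\abs{T}_\infty .
\]
All implied constants depend only on $[F:\Q]$ and $\epsilon$. We write $A\lc B$ for $A\ll \cC^\epsilon B$.

We realize $\pi_v$ in its Kirillov model, with the norm of $L^2(d^\times y)$. A vector $f$ has the Whittaker function $W_f(g)=(\pi(g)f)(1)$ and gives the cusp form $\phi_f(g)=\sum_{\xi\in F^\times}W_f(a(\xi)g)$. The new vector $f^\circ$ is normalized by $\norm{f^\circ_\nu}=1$ and $f^\circ_\p(\delta^{-1})=1$, so that $\norm{f_\p^\circ}\asymp1$. For $\p\mid\n$ it transforms under $\mat abcd\in K_0(\p^{n})$ by $\omega(d)$. The convention of \cite{As} differs from ours by a right translation, which does not change the sup-norm. The newform we study is
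\[
\phi_\circ=\phi_{f^\circ}/\norm{\phi_{f^\circ}}_2,
\]
where $Z(\A)G(F)\backslash G(\A)$ has total mass one.

\subsection{Statement of results}

Write $\n=\n_0^2\n_2$ with $\n_2$ square-free. The main theorem of \cite{As} states that
\begin{equation}\label{eq:assing}
\norm{\phi_\circ}_\infty\ll_{F,\epsilon}\cC^\epsilon\,\No(\n_0\mathfrak m)^{\frac12}\Big(\abs{T}_\infty^{\frac5{12}}\No(\n_2)^{\frac13}+\abs{T}_\R^{\frac14}\abs{T}_\C^{\frac12}\No(\n_2)^{\frac14}\Big),
\end{equation}
with unspecified dependence on $F$. The local bound is $D^{3/4}N^{1/2}\abs{T}_\infty^{1/2}$.

\begin{theorem}\label{th:1}
For every number field $F$ and every $\pi$ as above,
\[
\norm{\phi_\circ}_\infty\ll_{[F:\Q],\epsilon}\cC^\epsilon\,\abs{d_F}^{\frac38}\,\No(\n)^{\frac14}\,\abs{T}_\R^{\frac5{12}}\,\abs{T}_\C^{\frac38}.
\]
\end{theorem}

A large discriminant also helps at the real places. Theorem~\ref{th:1} is a consequence of the following sharper statement.

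\begin{theorem}\label{th:2}
Under the same assumptions,
\[
\norm{\phi_\circ}_\infty\ll_{[F:\Q],\epsilon}\cC^\epsilon N^{\frac14}(D\abs{T}_\infty)^{\frac38}\bigg(1+\Big(\frac{\abs{T}_\R}{D^{1/2}\abs{T}_\C}\Big)^{\frac1{40}}+\Big(\frac{\abs{T}_\R}{D\abs{T}_\C}\Big)^{\frac1{24}}\bigg).
\]
In particular the exponent is $\frac38$ at all archimedean places if $\abs{T}_\R\le D^{1/2}\abs{T}_\C$.
\end{theorem}

\begin{rem}
For fixed $F$, Theorem~\ref{th:1} contains \eqref{eq:assing} and also \cite[Theorem~1.2]{As}. Over $\Q$ the level exponent $\frac14$ was obtained by Khayutin, Nelson and Steiner \cite{KNS} for square-free level and trivial character, and by Comtat \cite{Co} for maximally ramified character. By Templier's examples \cite{Te} it cannot be lowered if all characters are allowed.
\end{rem}

\begin{rem}
Every newform satisfies $\norm{\phi_\circ}_\infty\gg \cC^{-\epsilon}D^{1/4}$. This follows from \eqref{eq:norm} below, since a form is at least as large as its Whittaker function. So the true exponent of $D$ lies in $[\frac14,\frac38]$. We do not determine it, and for a fixed totally real field we do not improve on $\frac5{12}$. Our constants are ineffective because we use Siegel's theorem.
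\end{rem}

\subsection{Guide to the rest of the paper}

Section~\ref{sec:red} collects estimates that are uniform in $F$ and defines a height that separates the cusps from the bulk. Section~\ref{sec:whit} deals with points of large height.

In Section~\ref{sec:bulk} we write the square of a form in $\pi$ as the integral of a form $\phi_f$ against a quaternary theta kernel. We split this kernel into a unary factor $\theta$ and a ternary factor $h$, and bound $\norm{\theta\phi_f}_2$ and $\norm{h}_2$ separately. The first norm is a mean value of $L$-functions over unramified Hecke characters. The second leads to a matrix count. We solve it without reduction theory, by playing duality of lattices against multiplicativity of Hecke operators (Proposition~\ref{pr:count}). These two estimates are what makes the result uniform in $F$. The theorems are proved in Section~\ref{sec:end}, and the local computations are in the appendix.

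Several ideas come from elsewhere. Theta kernels were brought into the sup-norm problem by Steiner, Khayutin and Nelson, see \cite{KNS}. That $\theta\phi$ lifts to $\phi^2$ is an observation of Selberg \cite{Ci}. The splitting of the kernel and the expansion of $\abs{\theta}^2$ are used by Nelson \cite{Ne1,Ne2}, and the matching separation of $L$-values appears in \cite{BKY}. Our archimedean test vectors are in the spirit of \cite{BR,NV}. The self-improving inequality in the count is akin to Iwaniec's device for sums of Hecke eigenvalues \cite{Iw}.

\section{The reduction step}\label{sec:red}

\subsection{Analytic preliminaries}

Let $\lambda(\ga)$ and $\lambda_{\Ad}(\ga)$ be the Dirichlet coefficients of $L(s,\pi)$ and $L(s,\Ad\pi)$.

\begin{lemma}\label{lm:L}
We have $\cV=D^{1/2}\cC^{o(1)}$ and $L(1,\Ad\pi)=\cC^{o(1)}$. Moreover
\[
\sum_{\No(\ga)\le X}\big(\abs{\lambda(\ga)}^8+\abs{\lambda_{\Ad}(\ga)}^2\big)\lc X^{1+\epsilon}.
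\]
\end{lemma}
\begin{proof}
The first claim is the Brauer--Siegel theorem in fixed degree. The others are standard for fixed $F$, and we check their uniformity.

Let $\alpha_\p\le q^{7/64}$ be the larger modulus of the two Satake parameters \cite{BB}. By \cite{Ki,KS}, $\Pi=\mathrm{Sym}^4\pi$ is an isobaric sum of unitary cuspidal representations. The series $-L'/L(s,\Pi\times\tilde\Pi)$ has non-negative coefficients, and by the Hadamard factorization it is $O(\log\cC)$ at $s=1+\epsilon/2$. Thus $\sum\alpha_\p^8q^{-1-\epsilon/2}\ll\log\cC$. Treating the primes of bounded norm trivially, we get $\sum\alpha_\p^8q^{-1-\epsilon}=o(\log\cC)$; compare \cite{Li}. Rankin's trick now gives the moment bounds. By convexity, $L(1,\Ad\pi)\lc1$, and the residues of the twists of $L(s,\Ad\pi)$ and $L(s,\pi\times\tilde\pi)$ are $\lc1$.

The series $Z(s)=\zeta_F(s)L(s,\Ad\pi)$ has non-negative coefficients. By the proof of \cite[Proposition~1.1]{HL}, its residue is $\gg(1-\beta)\cC^{-O(1-\beta)}$ for any $\beta\in(\frac34,1)$ with $Z(\beta)\le0$. So it suffices to show that its real zeros satisfy $1-\beta\gg\cC^{-\epsilon}$. For Dedekind zeta functions of bounded degree this holds by the theorems of Stark \cite{St} and Siegel. If $\pi$ is not dihedral, the appendix to \cite{HL} excludes zeros of $L(s,\Ad\pi)$ with $1-\beta\le c/\log\cC$. If $\pi$ is dihedral, then $Z(s)=\zeta_E(s)L(s,\chi)$ for a Hecke character $\chi$ of a quadratic extension $E$. Either $\chi$ is quadratic and $Z$ is a Dedekind zeta function, or the classical zero-free region applies. Both zero-free regions come from \cite[Lemma~5.9]{IK}, whose constant depends only on the degree.
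\end{proof}

We recall the Rankin--Selberg integral. For $\bu\neq0$ let $\tau_\bu\in SL_2$ have bottom row $\bu$. For pure tensors $f\in\pi$ and $\varphi\in\mathcal S(\A^2)$ put
\[
\mathcal I(t)=\abs{t}\int_{[SL_2]}\sum_{0\ne\bu\in F^2}\varphi(\bu\tau a(t))\,\abs{\phi_f(\tau a(t))}^2d\tau .
\]
For a unitary Hecke character $\chi$ and $\Re s>1$, unfolding gives
\begin{equation}\label{eq:RS}
\begin{gathered}
\int_{F^\times\backslash\A^\times}\mathcal I(t)\chi(t)\abs{t}^{s-1}d^\times t=\prod_vZ_v(s,\chi),\\
Z_v(s,\chi)=\int_{F_v^2}\varphi_v(\bu)\int_{F_v^\times}\abs{W_{f_v}(a(y)\tau_\bu)}^2\chi_v(y)\abs{y}_v^{s-1}d^\times y\,d\bu .
\end{gathered}
\end{equation}
For unramified data, $Z_\p=L_\p(s,\pi\times\tilde\pi\otimes\chi)/\zeta_\p(2)$. By unitarity, $Z_v(1,1)=\norm{f_v}^2\int\varphi_v$ at every place. For $\chi=1$ the left side has residue $\asymp\cV\norm{\phi_f}_2^2\int\varphi$ at $s=1$. Lemma~\ref{lm:L} therefore yields
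\begin{equation}\label{eq:norm}
\norm{\phi_{f^\circ}}_2^2=D^{-1/2}\cC^{o(1)}.
\end{equation}

\subsection{Lattice points and heights}

A \emph{body} in $\A^\ell$ is a product $\Omega$ of symmetric convex bodies at the infinite places and lattices at the finite places, almost all equal to $\op^\ell$. Let $\Omega^*$ be its dual with respect to $\psi$ and a non-degenerate $F$-bilinear form. Put $\sharp\Omega=\sharp(F^\ell\cap\Omega)$, and let $\lambda>0$ act by dilation at infinity. We only use that $\sharp\Omega$ counts the points of a $\mathbb Z$-lattice of bounded rank in a convex body. If $\lambda_i$ are the successive minima, then $\sharp(\lambda\Omega)\asymp\prod(1+\lambda/\lambda_i)$ by \cite{BHW}. Together with the theorems of Minkowski and Mahler \cite[Chapter~VIII]{Ca}, this gives three facts.
\begin{itemize}
\item Every translate of $2\Omega$ contains $O(\sharp\Omega)$ points of $F^\ell$.
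\item \emph{Duality}: $\sharp\Omega\asymp\vol(\Omega)\,\sharp\Omega^*$.
\item \emph{Convexity}: up to $O(1)$, the function $\log\sharp(\lambda\Omega)$ is convex in $\log\lambda$.
\end{itemize}
A \emph{box of size} $B$ is a translate of $\{x\in\A:\abs{x}_v\le\abs{t}_v\text{ for all }v\}$, where $\abs{t}=B$. The number of elements of $F$ in such a box is
\begin{equation}\label{eq:box}
\ll1+B^{1/2}+BD^{-1/2}.
\end{equation}
Indeed, it is $O(1)$ for $B\le1$ by the product formula, and $O(BD^{-1/2})$ for $B\ge D$ by duality. Convexity covers the range between.

For $\bc\in\mathbb P^1(F)$ put $y(g,\bc)=\abs{\det g}^{-1}\prod_v\norm{g^{-1}\bc}_v^{-2}$, using the normalized $K_v$-invariant norms. Let $\hgt(g)=\max_\bc y(g,\bc)$.

\begin{lemma}\label{lm:cusps}
For $B\ge1$, the sum of those $y(g,\bc)$ that exceed $1/B$ is $\ll\hgt(g)+B^\epsilon$.
\end{lemma}
\begin{proof}
We may assume $g=n(x)a(y)$ with $\abs{y}=\hgt(g)\ge1/B$. The remaining cusps $\bc=(\xi,1)$ have $y(g,\bc)\le\min(\abs y,\abs y^{-1})\le1$. If $y(g,\bc)\ge1/B$, then
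\[
\prod_v\max(1,\abs{(\xi-x)/y}_v)\le(B/\abs{y})^{1/2}.
\]
This puts $\xi$ in one of $O((B/\abs y)^{1/2}B^\epsilon)$ boxes of size $O((B\abs y)^{1/2})$. So there are $O(B^{1+\epsilon})$ such cusps. Now sum dyadically.
\end{proof}

For a tuple $i=(i_\p)$ with $0\le i_\p\le n_\p$, let $a_i=\prod_\p\diag(1,\varpi^{i_\p})$ and $L_i=\prod_\p q^{\max(i_\p,n_\p-i_\p)}$. We measure the closeness of $g$ to the cusps by
\[
Y(g)=\max_i\,L_i^{-1/2}\hgt(ga_i).
\]

\section{Bounds via Whittaker expansions}\label{sec:whit}

\begin{prop}\label{pr:whit}
If $1\le Y_0\le\abs{T}_\infty^{1/3}$ and $Y(g)\ge Y_0$, then $\abs{\phi_\circ(g)}^4\lc D^{5/4}N\abs{T}_\infty^2Y_0^{-2}$.
\end{prop}
\begin{proof}
We may assume $ga_i=n(x)a(y)k$ with $k\in K$ and $\abs y\ge L^{1/2}Y_0$, where $L=L_i$. Let $S$ be the set of places dividing $\n\infty$, and put $W_v(u)=W_{f_v^\circ}(a(u)ka_i^{-1})$. Let $\ga$ be the part of $\xi y\df$ prime to $\n$. Then
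\[
\abs{\phi_{f^\circ}(g)}\le\sum_{\xi\in F^\times}\frac{\abs{\lambda(\ga)}}{\No(\ga)^{1/2}}\prod_{v\in S}\abs{W_v(\xi y)}.
\]

Let $\p\mid\n$ and $l=\max(i,n-i)$. The vector $\pi(ka_i^{-1})f^\circ_\p$ is fixed by the principal congruence subgroup of level $\p^n$, and it is an eigenvector of the one of level $\p^l$. So $W_\p$ is supported in $\p^{-n}\df^{-1}$, on a single coset of $\p^{-l}\df^{-1}$. Further, $\abs{W_\p}$ is constant on the cosets of $\op^\times\cap(1+\p^{\lfloor n/2\rfloor})$, as in \cite{Sa,As}. To see this, write $ka_i^{-1}$ as a product of an upper triangular matrix, $\mat10{\varpi^j}1$ and an element of $K_0(\p^n)$. For a unit $u\equiv1\bmod\p^{\min(j,n-j)}$ there is $b\in\op$ such that $\mat10{-\varpi^j}1\mat ub01\mat10{\varpi^j}1\in K_0(\p^n)$. We call these cosets \emph{cells}.

At infinity we use $e^{\pi t/2}K_{it}(z)\ll t^{-1/4}(t^{1/3}+\abs{z-t})^{-1/4}$ for $t\ge1$, and the exponential decay for $z\ge2t$. The decay lets us assume $\abs{\xi y}_\nu\lc\abs{T_\nu}_\nu$. Cut each dyadic shell in $F_\nu^\times$ into cells of relative radius $T_\nu^{-2/3}$. Then $\sup\abs{W_\nu}^2$ is $O(1)$ on average over the cells of a shell.

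Group the $\xi$ by their valuations at $\p\mid\n$ and their dyadic sizes at infinity. There are $\lc1$ non-empty groups. Within a group, $\No(\ga)\asymp A$ for some $A\lc DN\abs T_\infty/(L^{1/2}Y_0)$, and each $\ga$ occurs $O(1)$ times. The group lies in a box of size $O(A)$, and also in a box of size $\lc DL^{1/2}\abs T_\infty/Y_0$. By \eqref{eq:box} its cardinality $P$ satisfies
\[
P\ll A^{1/2}+AD^{-1/2},\qquad P\lc D^{1/2}L^{1/2}\abs T_\infty/Y_0 .
\]
A product of cells lies in a box of size $O(A/J)$, where $J=\No(\n_0)\abs T_\infty^{2/3}$. Since $\norm{W_\p}\asymp1$, we get
\[
\sum_\xi\prod_{v\in S}\abs{W_v(\xi y)}^2\lc J+(AJ)^{1/2}+AD^{-1/2}.
\]
Apply H\"older's inequality with exponents $8,\frac83,2$, then Lemma~\ref{lm:L} and \eqref{eq:norm}. For some group we obtain
\[
\abs{\phi_\circ(g)}^4\lc D(P/A)^{3/2}\big(J^2+AJ+A^2/D\big)\ll DJ^2+DJP^{3/2}A^{-1/2}+P^{3/2}A^{1/2}.
\]
Here $P^{3/2}A^{-1/2}\ll D^{1/4}+PD^{-1/4}$. The three terms are thus $\lc DN\abs T_\infty^{4/3}$, $D^{5/4}N\abs T_\infty^{5/3}/Y_0$ and $D^{5/4}N\abs T_\infty^2/Y_0^2$. The last one is the largest.
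\end{proof}

\section{Bounds in the bulk}\label{sec:bulk}

Fix $\mu\in[\frac13+\epsilon,\frac12-\epsilon]$. Call a real place \emph{large} if $T_\nu$ exceeds a suitable constant depending on $\epsilon$. At large places put $M_\nu=T_\nu^\mu$ and $H_\nu=T_\nu/M_\nu^2$. Let $\bM$ and $\bH$ be the products of these numbers, and let $K'$ be the product of the groups $SO_2(\R)$ at the large places. We also fix a prime $\q\nmid2\n\df$ with $\No(\q)\lc1$.

\begin{prop}\label{pr:bulk}
If $Y(g)\le\cC$, then
\[
\abs{\phi_\circ(g)}^4\lc D^{\frac32}N\abs T_\C^{\frac32}\abs T_\R^2\,\frac{\Delta}{\bM},\qquad\text{where}\quad \Delta=1+\frac{Y(g)^2}{\bH^2\abs T_\C}+\frac{\bM}{\bH(D\abs T_\C)^{1/2}}.
\]
\end{prop}

The proof takes up this section.

\subsection{The theta kernel}

Let $V$ be the space of $2\times2$ matrices, with the quadratic form $\det$ and the pairing $\tr(x\bar y)$, where $\bar y$ is the adjugate. For a Schwartz function $\Psi$ on $V$ put
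\[
\Psi^\flat\mat abcd=\iint\Psi\mat a{x}c{x'}\psi(bx'-dx)\,dx\,dx'.
\]
Right translation of $\Psi$ by $\tau\in SL_2$ corresponds to the Weil representation $\omega_V(\tau)$ on $\Psi^\flat$. Define a unitary action of $PGL_2$ by $(\rho(g)\Psi)^\flat(x)=\Psi^\flat(g^{-1}xg)$. A change of variables shows that
\begin{equation}\label{eq:rho}
\rho(n(b))\Psi(x)=\psi(b\det x)\Psi(n(-b)x),\qquad\rho(a(y))\Psi(x)=\abs y\,\Psi(\diag(1,y)x).
\end{equation}
On $SL_2$ the action $\rho$ is left translation combined with the Weil representation on $\Psi$. By Poisson summation,
\[
\Theta_\Psi(g,\tau):=\sum_{x\in V(F)}\rho(g)\Psi(x\tau)=\sum_{x\in V(F)}\omega_V(\tau)\Psi^\flat(g^{-1}xg),
\]
so this kernel is left invariant under $G(F)\times SL_2(F)$.

Locally or globally, we say that $(\Psi,f)$ \emph{represents} a pair of vectors $(w,w')$ if
\[
\abs y\int_{\det x=y}\Psi(x)\pi(x)f\,dx=w(y)\,w'\qquad\text{for all }y.
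\]
The measure on the fibre is transported from $SL_2$.

\begin{lemma}\label{lm:theta}
If $(\Psi,f)$ represents $(w,w')$, then
\[
\int_{[SL_2]}\Theta_\Psi(g,\tau)\phi_f(\tau)\,d\tau=\omega(\det g)^{-1}\phi_w(g)\phi_{w'}(g).
\]
\end{lemma}
\begin{proof}
Singular $x$ contribute nothing, as $\phi_f$ is cuspidal. For $g=n(b)a(y)$, unfolding and \eqref{eq:rho} turn the remaining terms into
\[
\omega(y)^{-1}\sum_{\xi\in F^\times}\psi(b\xi)\,\abs{\xi y}\int_{\det x=\xi y}\Psi(x)\phi_f(gx)\,dx,
\]
which is the right side. Such $g$ are dense in $Z(\A)G(F)\backslash G(\A)$.
\end{proof}

\subsection{The test data}

We need the following local bodies. At $\p$ put $R_j=\mat{\op}{\p^{-j}}{\p^{n-j}}{\op}$ for $0\le j\le n$. At $\nu$ let $x=x_++x_-$ be the orthogonal decomposition with $x_+$ in $\R\cdot SO_2(\R)$ or $\R\cdot SU_2(\C)$. With the Frobenius norm, put
\[
\Omega_\sigma=\{\norm{x_+}\le1,\ \norm{x_-}\le1/\sigma\},\qquad\sigma\ge1.
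\]
At a real place write $x=x_0+x_1\sX+x_2\sW+x_3\sZ$, where $\sX=\mat0110$, $\sW=\mat01{-1}0$ and $\sZ=\mat100{-1}$. At a large place put
\[
\Omega_{M,H}=\{\abs{x_0}\le1,\ \abs{x_1}\le1/H,\ \abs{x_2}\le1/M,\ \abs{x_3}\le1/(MH)\}.
\]

To a local $\Psi$ we attach $s_\Psi(\gamma)=\abs{\det\gamma}^{-1}\langle\Psi,\rho(\gamma)\Psi\rangle$. A \emph{lift} of a function $s$ is a Schwartz function $\Phi$ on $V$ with $s(\gamma)=\int\Phi(t\gamma)\abs t^2d^\times t$. We say that $\Phi$ has \emph{type} $(c;\Omega,\Omega')$ if
\[
\Phi\ll c\vol(\Omega)^{-1/2}\one_\Omega\qquad\text{and}\qquad\hat\Phi\ll c\vol(\Omega')^{-1/2}\one_{\Omega'}.
\]
At archimedean places $\one_\Omega$ is to be read here as $(1+\norm x_\Omega)^{-10}$, where $\norm\cdot_\Omega$ is the norm with unit ball $\Omega$. The next lemma is proved in the appendix.

\begin{lemma}\label{lm:data}
There are vectors $w_v$, $f_v$ with $\norm{f_v}\ll1$ and functions $\Psi_v$ with the following properties. Except at large places, $(\Psi_v,f_v)$ represents $(w_v,w_v)$. Each $f_\p$ is an eigenvector of $a(\op^\times)$. Below, $\mathcal U_v$ is the span of the functions $s\mapsto\Psi_v^\flat(s+z)$ on $F_v$, where $\tr z=0$.
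\begin{itemize}
\item[(a)] Let $\p\ne\q$ and $\sV_\p=q^n\No(\df_\p)$. Then $w_\p=f_\p^\circ$, and $\mathcal U_\p$ consists of functions on $\frac12\op/\op$. The function $s_\Psi/\sV_\p$ has a lift that is a sum of $O(n+1)$ functions of type $(q^{-n/2}\No(\df_\p)^{-1};\Omega,\Omega')$. Here $\Omega$, $\Omega'$ are scalar multiples of lattices $R_j$, and $\vol(\Omega)\vol(\Omega')\le q^{2n}$. For $\p\nmid2\n\df$ all implied constants are $1+O(q^{-2})$.
\item[(b)] At $\q$ put $\sV_\q=1$. Then $w_\q=\one_{1+\q}$, and $\Psi_\q$ transforms under $\rho(n(\q^{-1}))$ by a non-trivial character. For an absolute constant $c$, the function $\Psi_\q^\flat$ is bounded by $\No(\q)^c$, supported in $\q^{-c}V(\op)$ and invariant under $\q^cV(\op)$.
\item[(c)] Let $\nu$ be archimedean but not large, and $\sV_\nu=T_\nu^3$. Then $w_\nu=f_\nu^\circ$. The space $\mathcal U_\nu$ is spanned by one positive Gaussian, whose axes have ratio $T_\nu$ if $\nu$ is complex. The function $s_\Psi/\sV_\nu$ has a lift $\mathbb E_\sigma\Phi_\sigma$, an average over $\sigma\in[1,T_\nu]$ with $\mathbb E\sigma^{-2}\ll T_\nu^{-2+\epsilon}$. Here $\Phi_\sigma$ has type $(\sigma^{-1};\Omega,\Omega')$, and $\Omega$, $\Omega'$ are scalar multiples of $\Omega_\sigma$ of volume $\asymp1$.
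\item[(d)] Let $\nu$ be large and $\sV_\nu=TH$. Then $\abs{\langle w_\nu,f_\nu^\circ\rangle}\gg M^{-1/2}$. The vector $w_\nu$ is a limit, in the smooth topology, of sums of eight vectors $w'$ such that $(w_\nu,w')$ is represented by a pair $(\Psi_\nu,f_\nu)$. Let $\mathcal D$ be any word of length at most two in $H^{1/2}s$ and $H^{-1/2}\partial_s$, acting on $\Psi_\nu^\flat(s+z)$. Then, uniformly in these pairs, $s_{\mathcal D\Psi}/\sV_\nu$ has a lift of type $(T^\epsilon/(MH);\Omega_{M,H},T\Omega_{M,H}\sX)$.
\end{itemize}
\end{lemma}

Put $w=\otimes w_v$ and
\[
\sV=\prod_v\sV_v\asymp DN\abs T_\C^{3/2}\abs T_\R\bH.
\]

We now split the kernel along $V=F\oplus V^0$, where $V^0$ is the space of matrices of trace zero. On the metaplectic group, $\omega_V=\omega_1\otimes\omega_3$. For $u\in\mathcal S(\A)$ let $\theta_u(\tau)=\sum_{\xi\in F}\omega_1(\tau)u(\xi)$. Then $\Theta_\Psi(g,\tau)=\theta_u(\tau)$ with $u=h_\Psi(g,\tau)$, where
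\[
h_\Psi(g,\tau)(s)=\sum_{z\in V^0(F)}\omega_3(\tau)\Psi^\flat(s+g^{-1}zg).
\]
By Poisson summation,
\[
\abs{\theta_u(\tau)}^2=\sum_{\bu\in F^2}A_u(\bu\tau),\qquad A_u(x,y)=\int_\A u(s+\tfrac x2)\overline{u(s-\tfrac x2)}\psi(2sy)\,ds.
\]
Suppose first that $u$ is a pure tensor. Let its finite components be indicator functions of the cosets that occur in (a) and (b). Let its infinite components be the Gaussians from (c), and $e^{-\pi H(s-s_0)^2}\psi(s_1s)$ at large places. Then $\abs{A_u}\le\norm u^2\varphi$ for a single function $\varphi=\otimes\varphi_v$ with $\varphi(0)=1$ and $\int\varphi\lc1$. Each $\varphi_\p$ is the indicator function of a product of two fractional ideals. Each $\varphi_\nu$ is a positive centred Gaussian, with axis ratio $O(T_\nu)$ if $\nu$ is complex.

We dilate $\varphi_\infty$ so that $\int\varphi\ge2$. Then $\sum_\bu\varphi(\bu\tau)\ge2$ by Poisson summation, so the term $\bu=0$ is at most the sum of the others.

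Now expand $h_\Psi$ in such pure tensors. This takes $\lc1$ cosets at $2\q$, and the usual resolution of the identity by Gaussians at large places. Apply the Cauchy--Schwarz inequality with the weights $(1+Hs_0^2+s_1^2/H)^{2}$. For $\alpha\in L^2(K')$ of norm one, this gives
\begin{equation}\label{eq:CS}
\Big|\int_{K'}\alpha(k)\int_{[SL_2]}\Theta_\Psi(gk,\tau)\phi_f(\tau)\,d\tau\,dk\Big|^2\lc\mathcal I(1)\sum_{\mathcal D}\int_{[SL_2]}\Big\|\int_{K'}\alpha(k)h_{\mathcal D\Psi}(gk,\tau)\,dk\Big\|_{L^2(\A)}^2d\tau .
\end{equation}
Here $\mathcal D$ runs over products of the words in (d), and $\mathcal I$ is formed with $f$ and $\varphi$.

\subsection{The unary factor and its spectral expansion}

Let $\chi$ run over the unitary Hecke characters that are unramified at all finite places. Write $\chi_\nu(y)=\abs y^{ib_\nu}(y/\abs y)^{j_\nu}$. Let $d\chi$ be Lebesgue measure on each line $\{\chi\abs\cdot^{it}\}$. Analytic conductors $C(\cdot)$ include the power of $D$.

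\begin{lemma}\label{lm:moment}
For complex $\nu$ fix $1\le J_\nu\le\cC^{2}$. Let $\mathcal X$ be the set of $\chi$ with $\abs{b_\nu}\le\cC^\epsilon$ for all $\nu$ and $J_\nu\le1+\abs{j_\nu}<2J_\nu$ for complex $\nu$. For $\Pi=1$ and for $\Pi=\Ad\pi$,
\[
\int_{\mathcal X}\frac{\abs{L(\frac12,\Pi\otimes\chi)}^2}{C(\Pi\otimes\chi)^{1/2}}\,d\chi\lc1.
\]
\end{lemma}
\begin{proof}
Put $\sF=D^{1/2}\prod J_\nu$. On $\mathcal X$ the conductor is constant up to $\cC^\epsilon$. It is about $\sF^2$ for $\Pi=1$, and it is $\gg\sF^6$ for $\Pi=\Ad\pi$. By the approximate functional equation \cite[Theorem~5.3]{IK}, we have to treat sums over $\No(\ga)\asymp B$ with $B\lc C(\Pi\otimes\chi)^{1/2}$. Polar terms occur on $O(1)$ lines and contribute $\lc1$.

Let $\Omega\subset\A$ be the body with components $\op$, $[-1,1]$ and $\{\abs{\Re z}\le1,\abs{\Im z}\le1/J_\nu\}$. It has volume $\asymp1/\sF$. Put $Z(t)=\sharp(t\Omega)-1$. Let $U\subset\A^\times\cap2\Omega$ be a neighbourhood of $1$ that contains $\prod\op^\times$, has measure $\cC^{-\epsilon}/\prod J_\nu$, and satisfies $\Re\chi\ge\frac12$ on $U$ for all $\chi\in\mathcal X$. Represent ideals by id\`eles, and apply Plancherel's formula to $t\mapsto\sum_\ga c(\ga)\sum_{\xi\in F^\times}\one_U(\xi\ga/t)$. Since $\cV\lc D^{1/2}$, we find
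\begin{equation}\label{eq:sieve}
\int_{\mathcal X}\Big|\sum_{\No(\ga)\asymp B}c(\ga)\chi(\ga)\Big|^2d\chi\lc\min\Big(\sF\max_{\abs t\asymp B}Z(t)\sum\abs{c(\ga)}^2,\ \ \sF^2\avg_{\abs t\asymp B}Z(t)^2\max\abs{c(\ga)}^2\Big).
\end{equation}
For $\abs t\ge\sF^2$ the dual of $t\Omega$ lies in a box of size $O(1)$. Hence $Z(t)\ll\sF+\abs t/\sF$ for all $t$. With Lemma~\ref{lm:L}, the first bound in \eqref{eq:sieve} settles the case $\Pi=\Ad\pi$.

For $\Pi=1$ it suffices to prove that
\begin{equation}\label{eq:Z2}
\avg_{\abs t\asymp B}Z(t)^2\lc B/\sF\qquad\text{for }1\le B\le\sF.
\end{equation}
Unfolding and Rankin's trick give $\avg Z(t)\ll\cV^{-1}B^{1+\epsilon}\int_\Omega\abs u^{1+\epsilon}d^\times u\lc B/\sF$.

Next take $B=\sF$, and put $Z^*(t)=\sharp(t^{-1}\Omega^*)-1$. Duality gives $1+Z\asymp1+Z^*$. Sorting pairs of points by their product, we obtain
\[
\avg Z(t)Z^*(t)\ll\frac1\cV\sum_{\xi\in F^\times}\int_{\A^\times}\one_\Omega(u)\one_{\Omega^*}(\xi/u)\,d^\times u .
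\]
Only $\xi\in\df^{-1}$ with $\Re\xi_\nu\ll1$ and $\Im\xi_\nu\ll J_\nu$ occur. The finite places give a divisor function and the real places give logarithms. At a complex place, for fixed $\abs u=\varrho$, the admissible angles have measure
\[
\ll\min\big(1,(J_\nu\varrho)^{-1},\varrho/\abs{\xi_\nu}\big)\ll(1+\abs{\xi_\nu})^{-1}.
\]
By \eqref{eq:box}, a unit cube at infinity contains $O(D^{1/2})$ points of $\df^{-1}$. So $\avg ZZ^*\lc1$, and therefore $\avg(1+Z)^2\lc1$.

Finally fix a ray $\{\lambda t\}$, and regard $Z$ as a function of the norm $B$ along it. Let $B_1\gg1$ be the first point at which $Z>0$. Convexity on $[B_1,\sF]$ gives
\[
\frac{Z(B)^2}B\ll\frac{\one_{B_1\le\sF}}{B_1}+\frac{(1+Z(\sF))^2}{\sF}\ll\sum_{1\ll 2^i\le2\sF}\frac{Z(2^i)}{2^i}+\frac{(1+Z(\sF))^2}{\sF}.
\]
Averaging over the rays proves \eqref{eq:Z2}.
\end{proof}

\begin{prop}\label{pr:unary}
We have $\mathcal I(1)\lc D^{-1/2}$.
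\end{prop}
\begin{proof}
Both $\varphi$ and $\abs{W_f}$ are right invariant under $a(\op^\times)$, so only unramified $\chi$ occur in \eqref{eq:RS}. We bound the local factors on $\Re s=\frac12$ by interpolation. We use from \cite{Ja1,Ja2} that $Z_v/L_v$ is entire, that $Z_v$ is bounded in vertical strips away from its poles, and that $\gamma_v(s)Z_v(s)$ equals, up to sign, the dual integral at $1-s$ formed with $\hat\varphi_v$.

On $\Re s=1$ unitarity gives $\abs{Z_v}\le\norm{f_v}^2\norm{\varphi_v}_1$, and likewise for the dual integral. Write $C_v$ for the local conductor of $\pi\times\tilde\pi\otimes\chi$. At $\p\mid2\n\df\q$ the $\epsilon$-factor has modulus $C_\p^{1/2-\Re s}$. The three lines theorem gives $Z_\p/L_\p\ll C_\p^{-1/4}\norm{\varphi_\p}_1^{1/2}$ on the central line.

At $\nu$ and on $\Re s=1$, the inner integral in \eqref{eq:RS} is bounded and homogeneous in $\bu$ for the character $(\chi_\nu\abs\cdot_\nu^{s-1})^2$. We integrate by parts along the scalar action on $\varphi_\nu$ or $\hat\varphi_\nu$. Each dilation derivative costs $O(1)$, and each rotation derivative costs $O(T_\nu)$. So at $s=1$ we gain any power of $E_\nu=1+\abs{b_\nu}+\abs{j_\nu}/T_\nu$, and correspondingly on the rest of the line. Write $L_\nu(s)=\prod\Gamma_\R(s+\mu_j)$, where $\Re\mu_j\ge0$. Apply the three lines theorem and Stirling's formula to
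\[
e^{s^2}Z_\nu(s,\chi)\prod_j\frac{s+\mu_j}{1+s+\mu_j},\qquad0\le\Re s\le1.
\]
This gives $Z_\nu(\frac12,\chi)\ll_AC_\nu^{-1/4}E_\nu^{-A}$.

Now invert \eqref{eq:RS} and shift the contour to $\Re s=\frac12$. We cross at most four poles, each with residue $\lc1$. Hence
\[
\cV\,\mathcal I(1)\lc1+\int\frac{\abs{L(\frac12,\chi)L(\frac12,\Ad\pi\otimes\chi)}}{\big(C(\chi)C(\Ad\pi\otimes\chi)\big)^{1/4}}\prod_\nu E_\nu^{-A}\,d\chi .
\]
This is $\lc1$ by the Cauchy--Schwarz inequality and Lemma~\ref{lm:moment}.
\end{proof}

\subsection{The ternary factor}

The map $\gamma\wedge x\mapsto(x\bar\gamma-\gamma\bar x,\ \bar\gamma x-\bar x\gamma)$ identifies $\Lambda^2V$ with $V^0\oplus V^0$. It takes $\gamma\wedge V$ to $\{(z,z'):z\gamma=\gamma z'\}$, and a multiple of the Pfaffian to $\det z-\det z'$. Put $\Xi(z,z')=\int\Psi^\flat(s+z)\overline{\Psi^\flat(s+z')}\,ds$. Up to a power of $\abs2_v$, which disappears globally,
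\begin{equation}\label{eq:section}
s_\Psi(\gamma)=\abs{\det\gamma}^{-1}\int_{V^0}\Xi(z,\gamma^{-1}z\gamma)\,dz=\int_{V/F_v\gamma}\Xi(\gamma\wedge x)\,dx .
\end{equation}
In particular $s_\Psi$ extends smoothly to $V\setminus\{0\}$.

At $\q$ we lift $s_\Psi$ by restricting it to primitive integral matrices, and then projecting to the eigenspace of $n(\q^{-1})$, acting from the left, that contains $s_\Psi$. This lift $\Phi_\q$ has type $(\No(\q)^{O(1)};\Omega,\Omega)$ with $\Omega=\q^{-O(1)}V(\op)$, and $\Phi_\q(0)=\hat\Phi_\q(0)=0$. Let $\Phi=\otimes\Phi_v$ be a product of local lifts with this component at $\q$. By Poisson summation the quantity
\[
E(\Phi)=\int_{\abs t\ge X}\sum_{0\ne\gamma\in V(F)}\Phi(t\gamma)\abs t^2d^\times t+\int_{\abs t\ge1/X}\sum_{0\ne\gamma\in V(F)}\hat\Phi(t\gamma)\abs t^2d^\times t,
\]
where $t\in F^\times\backslash\A^\times$, does not depend on $X>0$. The next lemma is a boundary case of the Siegel--Weil formula, compare \cite{GQT}. We include a direct proof.

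\begin{lemma}\label{lm:SW}
If $\det g_1=\det g_2$, then
\[
\int_{[SL_2]}\langle h_\Psi(g_1,\tau),h_\Psi(g_2,\tau)\rangle\,d\tau=E\big(\Phi(g_1^{-1}\cdot g_2)\big).
\]
\end{lemma}
\begin{proof}
For $\beta\in SL(V)(\A)$ let $I(\beta)$ be the integral over $[SL_2]$ of the theta series of $\beta\Xi$. The zero term of this series is an $SL(V)(\A)$-invariant functional of $\Xi$, so it vanishes by Lemma~\ref{lm:data}(b). Thus the integrand decays rapidly. We have to show that $I(\beta)=E(\beta\Phi)$.

Choose a basis $e_1,\dots,e_4$ of $V(F)$, and let $V'=\langle e_2,e_3,e_4\rangle$. Let $\mathsf N\cong\mathrm{Hom}(V',Fe_1)$ be the unipotent radical of the stabilizer of $Fe_1$. After a Fourier transform in $e_1\wedge V'$, the function $\Xi$ becomes a function $\hat\Xi(p,p')$ of two linear forms on $V'$. The group $SL_2$ acts linearly on $(p,p')$, and $\mathsf N$ acts through the character given by $p\wedge p'\in V'$. The pairs with a given non-zero value of $p\wedge p'$ form one free $SL_2(F)$-orbit. So the Fourier coefficient of $I$ along $\mathsf N$ at $e_2$ is $\int_{SL_2(\A)}\hat\Xi((p,p')\tau)\,d\tau$, where $p\wedge p'=e_2$. Integrating over $p'$ first, Fourier inversion turns its local factors into
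\[
\int_{F_v}\int_{F_v}\int_{\langle e_3,e_4\rangle}\Xi\big(y\,e_1\wedge e_2+(xe_1+e_2)\wedge z\big)\psi(\pm x)\,dz\,dy\,dx=\int_{F_v}s_\Psi(xe_1+e_2)\psi(\pm x)\,dx .
\]
The same coefficient of $E$ is $\int_{\A^\times}\int_\A\Phi(t(xe_1+e_2))\psi(\pm x)\,dx\,\abs t^2d^\times t$. One sees this by replacing $\abs t^2$ with a large power and continuing analytically. The two coefficients have the same local factors.

This applies to every non-zero frequency and to every translate. So $I(\beta)-E(\beta\Phi)$ is left invariant under $\mathsf N(\A)$ and $SL(V)(F)$, hence constant. It also transforms non-trivially under $n(\q^{-1})$. Therefore it is zero.
\end{proof}

\subsection{Estimating the geometric expansion}

From now on $\sharp\Omega$ counts the points of the self-dual lattice $g^{-1}V(F)g$ in a body $\Omega\subset V(\A)$. For $r>0$ define
\[
\cE_\Omega(r)=\frac1\cV\int_{\substack{t\in F^\times\backslash\A^\times\\ \vol(t\Omega)\le r^{-2}}}\frac{\sharp(t\Omega)-1}{\vol(t\Omega)^{1/2}}\,d^\times t .
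\]
Scaling $\Omega$ by an id\`ele does not change $\cE_\Omega$. For every $\sR\ge1$ we have
\begin{equation}\label{eq:convex}
\cE_\Omega(r)\ll\log(2\sR)\big(\sR+\cE_\Omega(\sR)+\cE_{\Omega^*}(\sR)\big)+r^{-1}.
\end{equation}
To see this, let $\vartheta_\Omega(r)$ be $r$ times the average of $\sharp(t\Omega)$ over $\vol(t\Omega)=r^{-2}$. Duality gives $\vartheta_\Omega(r)\asymp\vartheta_{\Omega^*}(1/r)$, which handles the scales below $1/(2\sR)$. Monotonicity gives $\vartheta_\Omega(2\sR)\ll\sR+\cE_\Omega(\sR)$. On $[1/(2\sR),2\sR]$, convexity bounds $\vartheta_\Omega$ by its values at the two ends.

Let $\mathcal W$ be the set of $\eta\in G(\A)$ with $\eta_\p\in\{1,\mat01{\varpi^n}0\}$ for $\p\mid\n$, with $\eta_\nu\in\{1,\sZ\}$ for real $\nu$, and with $\eta_v=1$ otherwise.

\begin{prop}\label{pr:count}
Let $\n$ be any ideal, of norm $N$, and let $\Omega=\prod_\p R_0\times\prod_\nu\Omega_{\sigma_\nu}$. Put $\bs=\prod_\nu\sigma_\nu$, $\sR=(DN)^{1/2}\bs$ and $\mathsf h=\max_i\hgt(ga_i)$. Suppose that $\sR,\mathsf h\le\cC^{O(1)}$. Then for $\eta\in\mathcal W$ and $r>0$,
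\[
\cE_{\Omega\eta}(r)\lc\sR\Big(1+\frac{\mathsf h^2}{N\bs^2}\Big)+\frac1r .
\]
\end{prop}
\begin{proof}
Put $\mathsf S=1+\mathsf h^2/(N\bs^2)$ and $\mathcal B=\sR^{-1}\max_\eta\cE_{\Omega\eta}(\sR)$, which is finite. Up to scalars and bounded dilations, duality permutes the bodies $\Omega\eta$. So \eqref{eq:convex} gives
\begin{equation}\label{eq:B}
\cE_{\Omega\eta}(r)\lc\sR(1+\mathcal B)+r^{-1}.
\end{equation}
We will show that $\mathcal B\lc\mathsf S+(\mathsf S(1+\mathcal B))^{1/2}$. This implies $\mathcal B\lc\mathsf S$, as required.

\emph{Step 1: unfolding.} Let $\norm\cdot_\p$ be the norm with unit ball $R_0$, and let $\norm\cdot_\nu$ be the normalized operator norm. Let $\mathsf d(x)\in[0,\infty]$ be the logarithm of the ratio of the singular values of $x$. If $x\in t\Omega_\sigma$, then $\abs t\gg\norm x(1+\sigma\min(1,\mathsf d))$. At a complex place $\arg t$ must also lie in a set of measure $O(\abs t/(\sigma\norm x))$. Put
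\[
f(x)=\prod_v\norm x_v^{-2}\prod_\nu\big(1+\sigma_\nu\min(1,\mathsf d(x_\nu))\big)^{-1-[F_\nu:\R]}.
\]
We have $\vol(\Omega)^{-1/2}\asymp\sR P$, where $P=D^{1/2}\prod_{\nu\text{ complex}}\sigma_\nu\le\sR$. Unfolding the integral therefore gives
\begin{equation}\label{eq:unfold}
\sR^{-1}\cE_{\Omega\eta}(\sR)\lc\sum_\gamma\abs{\det\eta}^{-1}f(\gamma\eta^{-1}).
\end{equation}
Here $\gamma\ne0$ runs through $g^{-1}V(F)g$ modulo $F^\times$, subject to $\abs{\det\eta}\prod_v\norm{\gamma\eta^{-1}}_v^2\ll\sR$.

\emph{Step 2: singular matrices.} These come from the maps $\bc\det(\,\cdot\,,\bc')$ with $\bc,\bc'\in\mathbb P^1(F)$. Let $y_i(\bc)$ be the $\p$-component of $y(ga_i,\bc)$. As a function of $i\in[0,n]$ it has the form $y_*(\bc)q^{-\abs{i-i_0}}$. Since $R_0$ lies in the maximal orders attached to $i=0$ and $i=n$,
\begin{equation}\label{eq:sing}
\norm\gamma_\p^{-2}\le\big(y_0(\bc)y_0(\bc')y_n(\bc)y_n(\bc')\big)^{1/2}=q^{-n}y_*(\bc)y_*(\bc').
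\end{equation}
The same bound holds for $\abs{\det\eta}_\p^{-1}\norm{\gamma\eta^{-1}}_\p^{-2}$, because $\eta_\p$ either fixes or swaps $0$ and $n$. So the term of $\gamma$ in \eqref{eq:unfold} is
\[
\ll N^{-1}\bs^{-2}\max_iy(ga_i,\bc)\max_iy(ga_i,\bc'),
\]
and both maxima are $\gg(\sR\mathsf h)^{-1}$. By Lemma~\ref{lm:cusps} the singular terms contribute $\lc\mathsf S$.

\emph{Step 3: invertible matrices.} Let $\Gamma=g^{-1}PGL_2(F)g$, and let $S$ be the set of places dividing $\n\infty$. Put $\Delta_v(x)=\norm x_v^2/\abs{\det x}_v\ge1$ and $\deg x=\prod_{v\notin S}\Delta_v(x)$. Let $U=\prod U_v\subset PGL_2(\A)$, where $U_\p$ is the image of $R_0^\times$ and $U_\nu=\{\mathsf d\le1/\sigma_\nu\}$. Define
\[
\beta(X)=\sum_{\gamma\in\Gamma,\ \gamma_S\in U_S^2,\ \deg\gamma\le X}\frac1{\deg\gamma}.
\]
By the product formula, the invertible terms of \eqref{eq:unfold} add up to $\lc\sum_{\gamma\in\Gamma}\kappa(\gamma)\mathcal L(\gamma)$. Here $\mathcal L=\one_{\deg\le c\sR}/\deg$ for a suitable constant $c$, and $\kappa$ is the function on $PGL_2(F_S)$ given by
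\[
\kappa(x\eta)=\prod_{v\in S}\Delta_v(x)^{-1-\epsilon}\prod_\nu\big(1+\sigma_\nu\min(1,\mathsf d(x_\nu))\big)^{-1-[F_\nu:\R]}.
\]
It changes by a bounded factor under left or right translation by $U_S$. Moreover $\norm\kappa_1\lc\vol(U_S)$. At infinity this is clear in polar coordinates. At $\p$ it follows from $\int_{R_0}\abs{\det x}^{-1+\epsilon}dx\ll\vol(R_0)$.

Let $u=\one_U/\vol(U)$ and $\mathcal P(x)=\sum_{\gamma\in\Gamma}u(\gamma x)$. As $\kappa\mathcal L\ll u*\kappa*\mathcal L*u$, we get in $L^2(\Gamma\backslash PGL_2(\A))$ that
\[
\sum_\gamma\kappa(\gamma)\mathcal L(\gamma)\ll\langle\mathcal P*\kappa,\mathcal P*\mathcal L\rangle\le\norm\kappa_1\norm{\mathcal P}_2\norm{\mathcal P*\mathcal L}_2 .
\]
On the Bruhat--Tits tree, the convolution square of $\Delta_\p^{-1-\epsilon}$ at distance $l$ is at most $(l+1)q^{-l(1+\epsilon)}(1+O(q^{-1-2\epsilon}))$. Hence $\mathcal L*\mathcal L\lc\one_{\deg\le c^2\sR^2}/\deg$. It follows that $\norm{\mathcal P}_2^2\le\beta(1)/\vol(U)$ and $\norm{\mathcal P*\mathcal L}_2^2\lc\beta(c^2\sR^2)/\vol(U)$. Altogether
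\[
\mathcal B\lc\mathsf S+\big(\beta(1)\beta(c^2\sR^2)\big)^{1/2}.
\]

\emph{Step 4: closing the loop.} Let $\gamma$ be counted by $\beta(c^2\sR^2)$. Choose $\eta\in\mathcal W$, trivial at finite places, with the same signs of the determinant as $\gamma$. Then $\gamma\in t\Omega\eta$ for a set of $t$ of measure $\gg D^{1/2}/P$ on which $\vol(t\Omega)^{-1/2}\asymp\sR P/\deg\gamma\gg1/\sR$. So \eqref{eq:B} with $r\asymp1/\sR$ gives $\beta(c^2\sR^2)\lc1+\mathcal B$.

It remains to show $\beta(1)\ll\mathsf S$. After cutting $U^2$ into $O(1)$ pieces, we may count the $\gamma\in\Gamma\cap U^4$ whose infinite components lie in a small fixed neighbourhood of $1$. For such an element, or a product of two, $\tr^2/\det-4$ is an algebraic integer that is small at every $\nu$. So it is zero. The representatives of trace $2$ are thus unipotent, and their pairwise products have trace $2$. Hence they fix a common cusp $\bc$. They are therefore of the form $1+\xi\gamma_0$, where $\gamma_0$ belongs to $\bc'=\bc$ in Step~2. We have $\norm{\xi\gamma_0}_\p\le1$ and $\norm{\xi\gamma_0}_\nu\ll1/\sigma_\nu$. By \eqref{eq:sing}, $\xi$ lies in a box of size $O(\mathsf h/(N^{1/2}\bs))$. Now apply \eqref{eq:box}.
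\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:bulk}]
Write $Y=Y(g)$. We first extend Proposition~\ref{pr:count} to the bodies of Lemma~\ref{lm:data}.

For $j\le n/2$, the lattice $R_j$ is the conjugate by $\diag(1,\varpi^j)$ of the lattice $R_0$ of level $\p^{n-2j}$, and $R_{n-j}$ is a multiple of its dual. We apply the proposition with this smaller level at the point $ga_j$. The new value of $\mathsf h^2$ is at most $Y^2\prod q^{n-j}$. So for any choice of lattices $R_j$, and for the bodies $\Omega_{\sigma_\nu}$ or their right $K_\nu$-translates at infinity,
\begin{equation}\label{eq:allj}
\cE_\Omega(r)\lc\sR(1+Y^2/\bs^2)+r^{-1},\qquad\sR=(DN)^{1/2}\bs .
\end{equation}

At a large place, right multiplication by $SO_2(\R)$ rotates both $x_+$ and $x_-$. For fixed $k$, the proportion of $k'$ with $x\in k\Omega_{M,H}k'$ is therefore
\[
\ll\min\Big(1,\frac1{M\norm{x_+}},\frac1{MH\norm{x_-}}\Big)\one_{2\Omega_H}(x)\ll\sum_{1\le\lambda=2^i\le M}\frac\lambda M\one_{2\lambda^{-1}\Omega_H}(x).
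\]
The square root of the volume ratio of $\lambda^{-1}\Omega_H$ to $\Omega_{M,H}$ is $\asymp M/\lambda^2$. Now let $\Omega$ have right $O_2(\R)$-translates of $\Omega_{M,H}$ as its large components. Up to scalars and bounded dilations, its dual has the same form. Put $\sigma_\nu=H_\nu$ at large places. By the last display, $\int\cE_{k\Omega k'}(1)\,dk'$ is bounded by the right side of \eqref{eq:allj} at $r\asymp1/\bM$. Using \eqref{eq:convex} with $1$ in place of $\sR$, we deduce for all $k\in K'$ that
\begin{equation}\label{eq:tube}
\int_{K'}\cE_{k\Omega k'}(r)\,dk'\lc\sR(1+Y^2/\bs^2)+\bM+r^{-1}.
\end{equation}

Let $I(k,k')$ be the integral in Lemma~\ref{lm:SW} for $\mathcal D\Psi$, $g_1=gk$ and $g_2=gk'$. By Lemma~\ref{lm:data}, the lift of $s_{\mathcal D\Psi}/\sV$ is an average over $\sigma$ of $\lc1$ functions of type $(c;\Omega,\Omega')$, where
\[
c\lc(DN^{1/2}\bM\bs)^{-1},\qquad\vol(\Omega)\vol(\Omega')\lc N^2\bM^4 .
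\]
For each of them we choose $X$ so as to balance the two halves of $E$. Each half is then $\ll c\cV$ times an integral $\cE(r)$ with $r^{-1}\lc N^{1/2}\bM$. The archimedean tails are covered by dyadic dilates of the bodies, and these form a convergent series. Since $c\cV\lc(\bM\sR)^{-1}$, the bound \eqref{eq:tube} yields
\[
\sup_k\int_{K'}\abs{I(k,k')}\,dk'\lc\frac\sV\bM\,\mathbb E_\sigma\Big(1+\frac{Y^2}{\bs^2}+\frac\bM{D^{1/2}\bs}\Big)\lc\frac{\sV\Delta}\bM .
\]
By Schur's test this bounds the last integral in \eqref{eq:CS}. Combine this with Lemma~\ref{lm:theta} and Proposition~\ref{pr:unary}, pass to the limit in Lemma~\ref{lm:data}(d), and take the supremum over $\alpha$. We get
\[
\int_{K'}\abs{\phi_w(gk)}^4dk\lc D^{-1/2}\sV\Delta/\bM .
\]
This also holds at all points of $gK_\q$, since they have the same $Y$. The average of $w$ over $K'K_\q$ is a multiple of $f^\circ$, with a factor $\gg\cC^{-\epsilon}\bM^{-1/2}$. By H\"older's inequality and \eqref{eq:norm},
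\[
\abs{\phi_\circ(g)}^4\lc D\bM^2\cdot D^{-1/2}\sV\Delta/\bM.
\]
As $\bM\bH\asymp\abs T_\R/\bM$, this is the claim.
\end{proof}

\section{The endgame}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{th:1} and \ref{th:2}]
Put
\[
M_0=\min\Big(\abs T_\R^{\frac12},\ \abs T_\R^{\frac25}\big(D^{\frac12}\abs T_\C\big)^{\frac1{10}},\ \abs T_\R^{\frac13}\big(D\abs T_\C\big)^{\frac16}\Big),\qquad Y_0^2=\max\Big(1,\ M_0\abs T_\C^{\frac12}D^{-\frac14}\Big).
\]
Since $\abs T_\R^{1/3}\le M_0\le\abs T_\R^{1/2}$, we can choose $\mu$ such that $\bM$ equals $M_0$ up to a factor $\cC^{O(\epsilon)}$. Also $Y_0\le\abs T_\infty^{1/4}$. If $Y(g)\le Y_0$, then
\[
\Delta\lc1+\frac{M_0^5}{\abs T_\R^2\abs T_\C^{1/2}D^{1/4}}+\frac{M_0^3}{\abs T_\R(D\abs T_\C)^{1/2}}\ll1,
\]
and we use Proposition~\ref{pr:bulk}. If $Y(g)\ge Y_0$, we use Proposition~\ref{pr:whit}. In both cases
\[
\abs{\phi_\circ(g)}^4\lc N(D\abs T_\infty)^{3/2}\,\abs T_\R^{1/2}/M_0 .
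\]
This is Theorem~\ref{th:2}. Theorem~\ref{th:1} follows from $M_0\ge\abs T_\R^{1/3}$.
\end{proof}

\appendix
\section{Evaluation of the local integrals}

Here we prove Lemma~\ref{lm:data}. Twisting $\pi_\nu$ by a character affects none of the assertions, so we take $\omega_\nu=1$ at infinity.

\subsection{Finite places}

For $n=0$ let $\Psi'=\one_{V(\op)}$. For $n\ge1$ let $\Psi'(x)=\chi(x_{22})\one_{R_0}(x)$, where $\chi=\bar\omega\one_{\op^\times}$. Integrating $\Psi'(x)\pi(x)$ over $\det x=y$ applies a standard Hecke operator to $f^\circ$. So $(\Psi',f^\circ)$ represents $(f^\circ(\cdot/\delta),f^\circ)$ up to the factor $\vol(SL_2\cap K_0(\p^n))\asymp q^{-n}\abs\delta^{3/2}$.

Put $e=\mat01{-\delta}0$, $f=\pi(e)f^\circ$ and $\Psi(x)=c\Psi'(xe)$. Then $(\Psi,f)$ represents $(f^\circ,f^\circ)$ for some $c\asymp q^n\abs\delta^{-1/2}$, and $\norm\Psi^2\asymp q^n\abs\delta^{-1}=\sV_\p$.

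For $n=0$, the function $\Psi^\flat$ is a multiple of $\one_{V(\op)}$. Hence $s_\Psi/\norm\Psi^2=\norm\gamma^{-2}$, which has the lift $\zeta_\p(2)^{-1}\one_{V(\op)}$. At $\q$ we replace this $\Psi$ by
\[
\one_{1+\q}(\det x)\avg_{b\in\q^{-1}}\psi(-b)\Psi(n(-b)x).
\]
With the same $f$, it represents $(\one_{1+\q},\one_{1+\q})$. By \eqref{eq:rho} it transforms under $n(b)$, $b\in\q^{-1}$, by $\psi(2b)$. This proves (b).

Now let $n\ge1$. Then $\Psi^\flat(x)$ is a multiple of $\chi(x_{21})\one_{R_n}(x)$, which gives the claim about $\mathcal U_\p$. Let $\gamma=\mat1bcd$ and $x'=\gamma^{-1}x\gamma$. Put $\sigma_+=x_{11}-x'_{22}$ and $\sigma_-=x_{11}-x'_{11}$. Then
\[
x_{21}=dx'_{21}+c\sigma_+,\qquad\sigma_-=bx'_{21}-cx_{12},\qquad x'_{12}x'_{21}=x_{12}x_{21}+\sigma_+\sigma_- .
\]
In the coordinates $(x_{11},\sigma_+,x_{12},x'_{21})$ the measure $dx$ acquires the factor $\abs{\det\gamma}$. The support conditions say that $x_{21}$ and $x_{21}'$ are units, that $x_{11},\sigma_\pm\in\op$, and that $x_{12}\in\p^{-n}$. Therefore
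\[
\frac{s_\Psi(\gamma)}{\norm\Psi^2}=\frac{\one[\abs b\le\max(1,q^n\abs c)]}{\max(1,q^n\abs c)}\avg_{\sigma\in\op}\chi(d+c\sigma).
\]
Put $m'=\max(m,1)$. The average equals $\chi(d)\one_{\p^{m'}}(c)$, except that for $m=0$ and $\abs c\ge1$ it equals $(1-q^{-1})\abs c^{-1}\one[\abs d\le\abs c]$. So a lift, as a function of $\mat abcd$, is
\begin{multline*}
\bar\chi(a)\chi(d)\sum_{j=0}^{n-m'}q^{-j}\one_{\p^{-j}}(b)\one[\max(1,q^n\abs c)=q^j]\\
+\one_{m=0}(1-q^{-1})q^{-n}\one_\op(a)\one_\op(d)\one_{\p^{-n}}(b)\one_{\op^\times}(c).
\end{multline*}
Write the shells in $c$, and for $m=0$ also those in $a$ and $d$, as differences of balls. We obtain $O(n+1)$ terms
\[
q^{-j}\xi(a,d)\one_{\p^{-j}}(b)\one_{\p^{n-j+i}}(c),\qquad\abs\xi\le\one_{\op^2},\quad\abs{\hat\xi}\le q^{-l}\one_{(\p^{-l})^2},
\]
where $l\in\{0,m'\}$, $i\in\{0,1\}$ and $i\le j\le n-l$. Here we have taken $\delta=1$. In general the different rescales the dual lattice and gives the factor $\No(\df_\p)^{-1}$.

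Such a term is bounded by $q^{-j}\one_{R_j}$, and $\vol(R_j)=q^{2j-n}$. Its Fourier transform is bounded by $q^{j-n-l-i}$ and supported in $\varpi^{-l}R_{n-l-j+i}$, which has volume $q^{n+2l-2j+2i}$. Since $l+i\le n$, this proves (a).

\subsection{Complex places and small real places}

Let $\nu$ be complex. Put
\[
\mathsf G_\sigma(x)=\exp\big(-2\pi(\norm{x_+}^2/\sigma+\sigma\norm{x_-}^2)\big),\qquad\mathsf c_\sigma=\tfrac12(\sigma+\sigma^{-1}),\qquad\mathsf s_\sigma=\tfrac12(\sigma-\sigma^{-1}).
\]
The quadratic form in the exponent equals $\mathsf c_\sigma\norm x^2-2\mathsf s_\sigma\Re\det x$. We take $\Psi^\flat$ proportional to $\mathsf G_T$. Completing the square shows that $\Psi$ is proportional to a right $SU_2$-translate of
\[
\Psi_z(x)=\exp\big(-2\pi\tr(x\diag(z,z^{-1})x^*)\big),\qquad z=e^{i\vartheta},\quad\cos\vartheta=1/\mathsf c_T .
\]

Let $k_z(y)=z\abs yK_{2it}(4\pi z\abs y)$, where $\abs y$ is the usual modulus. Then $f^\circ=k_1/\norm{k_1}$. For $f\in C_c^\infty(\C^\times)$ we have, with an absolute constant $c_0\ne0$,
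\[
\abs y_\nu\int_{\det x=y}\Psi_z(x)\pi(x)f\,dx=c_0\Big(\int fk_z\,d^\times y\Big)f^\circ(y)f^\circ .
\]
For $z=1$ this is the spherical transform of the Gaussian, computed in Iwasawa coordinates. It follows for $z>0$ by translation, and for $\Re z>0$ by analytic continuation. By \cite[6.521.3]{GR},
\[
\norm{k_z}^2\asymp\int_0^\infty\abs{K_{2it}(zr)}^2r\,dr=\frac{\pi\sinh(4t\vartheta)}{2\sinh(2\pi t)\sin(2\vartheta)}\asymp T .
\]
Also $\norm{\Psi_z}^2\asymp T^4$. So for a suitable unit vector $f$, the pair $(\Psi,f)$ represents $(f^\circ,f^\circ)$ with $\norm\Psi^2\asymp T^3$.

Put $A=\norm\gamma^2/2$ and $B=A^2-\abs{\det\gamma}^2$, again with the usual modulus. Gaussian integration gives
\[
\frac{s_\Psi(\gamma)}{\norm\Psi^2}=\frac1{A^2+\mathsf s_T^2B}=\int_0^1\frac A{(A^2+u\mathsf s_T^2B)^{3/2}}\frac{du}{2\sqrt{1-u}},\qquad\int\mathsf G_\sigma(t\gamma)\abs t_\nu^2d^\times t=\frac{c_1\mathsf c_\sigma A}{(A^2+\mathsf s_\sigma^2B)^{3/2}}.
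\]
So we may take $\Phi_\sigma$ to be a bounded multiple of $\mathsf G_\sigma/\mathsf c_\sigma$, where $\mathsf s_\sigma^2=u\mathsf s_T^2$ and $u$ has the density above. We have $\hat{\mathsf G}_\sigma(x)=\mathsf G_\sigma(ix)$ and $\mathbb E\sigma^{-2}\ll T^{-2}\log(2T)$.

At a real place with bounded $T$ we take $f=f^\circ$, and for $\Psi$ a multiple of $e^{-\pi\norm x^2}$. The same spherical transform applies. Here $s_\Psi$ is a multiple of $\norm\gamma^{-2}$, which lifts to the standard Gaussian, so $\sigma=1$. This proves (c).

\subsection{Large real places}

Recall that $T=M^2H$ and $T^{2\epsilon}\le H\le M$. Below, $u$ denotes any smooth function with bounded support whose derivatives are $O(1)$ up to an order $A$, which is large in terms of $\epsilon$. Put $z=2\pi y$, $\ell=\artanh(x_1/x_0)$ and $\mathbf x=(Hx_1,Mx_2,MHx_3)/x_0$. We use three classes of functions:
\begin{align*}
\mathcal K&:\quad(T/M)^{1/2}\,u\big(\tfrac{z-T}M\big)&&\text{in the Kirillov model},\\
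\mathcal T&:\quad TH\,e^{-2iT\ell}\,u(\mathbf x)&&\text{on }PGL_2(\R),\\
\mathcal Q&:\quad H(T/M)^{1/2}e^{-2iT\ell}\,u\big(\tfrac{2\pi\det x-T}M,\mathbf x\big)&&\text{on }\{x\in V:x_0>0\}.
\end{align*}
When we say that an operator preserves a class, we allow it to lower $A$ by two. On the support of $\Psi\in\mathcal Q$ we have
\begin{equation}\label{eq:sizes}
x_0\asymp MH^{\frac12},\quad x_1\ll MH^{-\frac12},\quad x_2\ll H^{\frac12},\quad x_3\ll H^{-\frac12},\quad x_0^2-x_1^2-\tfrac T{2\pi}\ll M .
\end{equation}
This support has volume $O(M/H)$, so $\norm\Psi^2\ll TH=\sV_\nu$.

\emph{Invariance properties.} Consider the operators
\begin{equation}\label{eq:ops}
(\sX-2iT)/H,\qquad\sW/M,\qquad\sZ/(MH).
\end{equation}
In the Kirillov model, with $\partial=z\,d/dz$,
\[
\sZ=2\partial,\qquad\sX=\tfrac iz\big(z^2+T^2+(\partial-\tfrac12)^2\big),\qquad\sW=\tfrac iz\big(z^2-T^2-(\partial-\tfrac12)^2\big).
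\]
So the operators \eqref{eq:ops} preserve $\mathcal K$. Acting by left translation, they also preserve $\mathcal T$. Indeed, along $\sX x$, $\sW x$, $\sZ x$ the derivatives of $\ell$ are $1$, $O(1/(MH))$, $O(1/M)$, and those of $\mathbf x$ are $O(H)$, $O(M)$, $O(MH)$.

On $y\Psi$, where $y=\det x$, the Weil representation acts by the Kirillov formulas, with $T^2$ replaced by the Casimir operator $-\frac14(\sX^2+\sZ^2-\sW^2+1)$ of left translation. On $\mathcal T$ this operator is $T^2+O(TH)$. Hence, under $\rho$, the operators \eqref{eq:ops} with $4iT$ in place of $2iT$ preserve $\mathcal Q$.

Next, $2s$ and $(2\pi i)^{-1}\partial_s$ act on $\Psi$ as
\[
x_0+x_3+\tfrac1{4\pi i}(\partial_{x_1}+\partial_{x_2})\qquad\text{and}\qquad\tfrac1{4\pi i}(\partial_{x_0}+\partial_{x_3})-x_1-x_2 .
\]
Put $\lambda=1-T/(2\pi(x_0^2-x_1^2))\ll M/T$. On $e^{-2iT\ell}$ these operators act by the factors $\lambda x_0+x_3\ll H^{-1/2}$ and $-\lambda x_1-x_2\ll H^{1/2}$. By \eqref{eq:sizes}, the derivatives of $u$ obey the same bounds. So the words $\mathcal D$ preserve $\mathcal Q$.

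Finally, let $x^0$ be the trace-free part of the argument of $\Psi^\flat$. Its entries act on $\Psi$ as $x_0+x_3-s$, $\ x_1-x_2$ and $-\frac1{4\pi i}(\partial_{x_0}-\partial_{x_3})$. By \eqref{eq:sizes}, the entries of
\begin{equation}\label{eq:pos}
H\big((2\pi/T)^{1/2}x^0-\sZ\big)
\end{equation}
preserve $\mathcal Q$.

\emph{The vector $w$.} Take $w=(z/M)^{1/2}u_0((z-T)/M)\in\mathcal K$, for a fixed bump function $u_0$ with $u_0(0)=1$. We have $f^\circ\asymp e^{\pi T/2}z^{1/2}K_{iT}(z)$ and $2e^{\pi T/2}K_{iT}(z)=\int e^{i(Tr-z\sinh r)}dr$. With $\hat u_0(r)=\int u_0(x)e^{-irx}dx$, this gives
\[
\abs{\langle w,f^\circ\rangle}\asymp M^{1/2}\Big|\int\hat u_0(M\sinh r)e^{iT(r-\sinh r)}dr\Big|=M^{-1/2}\big(2\pi+O(T/M^3)\big)\gg M^{-1/2}.
\]

The Dirac measure on $\R$ can be written as $u_1+u_2^{(A+2)}$ with $u_1,u_2\in C_c^A$. Apply this in turn to the three unitary groups generated by \eqref{eq:ops}. We get $w=\sum_{i\le8}\pi(k_i)f_i$ with $f_i\in\mathcal K$. Each $k_i$ is the image of a measure $e^{-2iTr_3/H}u(r_1,r_2,r_3)\,dr$ under $r\mapsto e^{r_1\sW/M}e^{r_2\sZ/(MH)}e^{r_3\sX/H}$. In these coordinates
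\[
\ell=\frac{r_3}H-\artanh\Big(\tan\frac{r_1}M\tanh\frac{r_2}{MH}\Big),
\]
and the last term is $O(1/T)$ together with its derivatives. After mollifying $u_1$ and $u_2$ we thus have $k_i\in\mathcal T$, and the sum approximates $w$. The function $\Psi(x)=w(\det x)k_i(x)/\det x$ on $x_0>0$ lies in $\mathcal Q$, and $(\Psi,f_i)$ represents $(w,\pi(k_i)f_i)$.

\emph{The lift.} Let $\Psi,\Psi'\in\mathcal Q$ and $m(\gamma)=\langle\Psi',\rho(\gamma)\Psi\rangle/(TH)$. Let $\epsilon'$ be small in terms of $\epsilon$. Suppose that $Z$ is a symmetric operator, that $Z'=\rho(\gamma)^{-1}Z\rho(\gamma)$, and that $(Z-c)/\varrho$ and $(Z'-c')/\varrho'$ preserve $\mathcal Q$, where $c,c'$ are real. Expanding $(c-c')^j$ by the binomial theorem gives
\[
m(\gamma)\ll\big((\varrho+\varrho')/\abs{c-c'}\big)^j\qquad\text{for }j\le A/2.
\]
We use this for linear combinations of the operators \eqref{eq:ops}, and for linear combinations of the entries of \eqref{eq:pos}. Two disjoint convex sets can be separated by a linear form. So $m(\gamma)$ is smaller than any prescribed power of $T$, unless each of the boxes
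\[
4T\sX+T^{\epsilon'}\big(O(H)\sX+O(M)\sW+O(MH)\sZ\big)\qquad\text{and}\qquad\sZ+O(T^{\epsilon'}/H)
\]
meets its own conjugate by $\gamma$.

A point of the first box is a positive multiple of some $\sX'$ with $\sX'^2=1$. The matrix $1+\sX'\sX$ conjugates $\sX$ to $\sX'$, and it is proportional to $1+O(T^{\epsilon'}/M)\sW+O(T^{\epsilon'}/(MH))\sZ$. So $\gamma=\gamma_1(a+b\sX)\gamma_2^{-1}$, with $\gamma_1$, $\gamma_2$ of this form. The second box then forces $(a+b)/(a-b)=1+O(T^{\epsilon'}/H)$. Thus $m(\gamma)$ is negligible unless $\mathbf x(\gamma)\ll T^{O(\epsilon')}$.

On the unit sphere the derivatives of $s_\Psi$ are $T^{O(1)}$, by \eqref{eq:section}. By interpolation, $s_\Psi$ and its first few derivatives are negligible outside this region, including near $\det\gamma=0$. Inside the region, right differentiation of $m$ by the operators \eqref{eq:ops}, with $4iT$ in place of $2iT$, produces coefficients of the same kind. Multiply $s_\Psi/(TH)$ by a fixed bump function of $\norm x$. Up to a negligible error we obtain a lift
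\[
\Phi(x)=e^{\pm4iT\ell}\,\tilde u(x_0,\mathbf x),\qquad\abs{x_0}\asymp1,\quad\mathbf x\ll T^{O(\epsilon')},
\]
where each derivative of $\tilde u$ costs at most $T^{O(\epsilon')}$. This gives the required bound for $\Phi$.

It remains to bound $\hat\Phi$. We suppress factors $T^{O(\epsilon')}$. The variables $x_2,x_3$ range over an area $1/T$, and integration by parts confines their frequencies to $O(M)$ and $O(MH)$. In $(x_0,x_1)$ the phase has a Hessian with both eigenvalues of size $T$, and the amplitude varies on scales at least $1/H\ge T^{-1/2}$. So this integral is $O(1/T)$. It is negligible unless the frequencies are within $T^{1/2}$ of a value of the gradient, which is $(O(T/H),O(T))$. Hence $\hat\Phi\ll T^{-2}$, with rapid decay outside $T\Omega_{M,H}\sX$. This proves (d).

\begin{thebibliography}{99}
\bibitem{As} E.~Assing. On sup-norm bounds part I: ramified Maa\ss\ newforms over number fields. \emph{J. Eur. Math. Soc.} 26 (2024), 1559--1609. Statements are quoted from arXiv:1710.00362.
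\bibitem{BR} J.~Bernstein and A.~Reznikov. Analytic continuation of representations and estimates of automorphic forms. \emph{Ann. of Math.} 150 (1999).
\bibitem{BHW} U.~Betke, M.~Henk and J.~M.~Wills. Successive-minima-type inequalities. \emph{Discrete Comput. Geom.} 9 (1993).
\bibitem{BB} V.~Blomer and F.~Brumley. On the Ramanujan conjecture over number fields. \emph{Ann. of Math.} 174 (2011).
\bibitem{BHMM} V.~Blomer, G.~Harcos, P.~Maga and D.~Mili\'cevi\'c. The sup-norm problem for $GL(2)$ over number fields. \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{BKY} V.~Blomer, R.~Khan and M.~Young. Distribution of mass of holomorphic cusp forms. \emph{Duke Math. J.} 162 (2013).
\bibitem{Ca} J.~W.~S.~Cassels. \emph{An introduction to the geometry of numbers}. Springer, 1959.
\bibitem{Ci} B.~Cipra. On the Shimura lift, apr\`es Selberg. \emph{J. Number Theory} 32 (1989).
\bibitem{Co} F.~Comtat. Optimal sup norm bounds for newforms on $GL_2$ with maximally ramified central character. \emph{Forum Math.} 33 (2021).
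\bibitem{FHMM} M.~Fraczyk, G.~Harcos, P.~Maga and D.~Mili\'cevi\'c. The density hypothesis for horizontal families of lattices. \emph{Amer. J. Math.} 146 (2024).
\bibitem{GQT} W.~T.~Gan, Y.~Qiu and S.~Takeda. The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula. \emph{Invent. Math.} 198 (2014).
\bibitem{GR} I.~S.~Gradshteyn and I.~M.~Ryzhik. \emph{Table of integrals, series, and products}. 7th edition, Academic Press, 2007.
\bibitem{HL} J.~Hoffstein and P.~Lockhart. Coefficients of Maass forms and the Siegel zero. With an appendix by D.~Goldfeld, J.~Hoffstein and D.~Lieman. \emph{Ann. of Math.} 140 (1994).
\bibitem{Iw} H.~Iwaniec. Small eigenvalues of Laplacian for $\Gamma_0(N)$. \emph{Acta Arith.} 56 (1990).
\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.
\bibitem{IS} H.~Iwaniec and P.~Sarnak. $L^\infty$ norms of eigenfunctions of arithmetic surfaces. \emph{Ann. of Math.} 141 (1995).
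\bibitem{Ja1} H.~Jacquet. \emph{Automorphic forms on $GL(2)$, part II}. Lecture Notes in Math. 278, Springer, 1972.
\bibitem{Ja2} H.~Jacquet. Archimedean Rankin--Selberg integrals. \emph{Contemp. Math.} 489 (2009).
\bibitem{KNS} I.~Khayutin, P.~D.~Nelson and R.~S.~Steiner. Theta functions, fourth moments of eigenforms, and the sup-norm problem II. arXiv:2207.12351.
\bibitem{Ki} H.~Kim. Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$. \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{KS} H.~Kim and F.~Shahidi. Cuspidality of symmetric powers with applications. \emph{Duke Math. J.} 112 (2002).
\bibitem{Li} X.~Li. Upper bounds on $L$-functions at the edge of the critical strip. \emph{Int. Math. Res. Not.} (2010).
\bibitem{Ne1} P.~D.~Nelson. The spectral decomposition of $\abs\theta^2$. \emph{Math. Z.} 298 (2021).
\bibitem{Ne2} P.~D.~Nelson. Bounds for twisted symmetric square $L$-functions via half-integral weight periods. arXiv:1912.06004.
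\bibitem{NV} P.~D.~Nelson and A.~Venkatesh. The orbit method and analysis of automorphic forms. \emph{Acta Math.} 226 (2021).
\bibitem{Sa} A.~Saha. Hybrid sup-norm bounds for Maass newforms of powerful level. \emph{Algebra Number Theory} 11 (2017).
\bibitem{St} H.~M.~Stark. Some effective cases of the Brauer--Siegel theorem. \emph{Invent. Math.} 23 (1974).
\bibitem{Te} N.~Templier. Large values of modular forms. \emph{Camb. J. Math.} 2 (2014).
\end{thebibliography}

\end{document}
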